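# Hearing the shape of a generic drum in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of recovering a bounded domain in $\mathbb R^n$, $n\ge3$, from its Dirichlet eigenvalues. We show that a Baire generic smooth domain with connected boundary is determined up to congruence among all smooth bounded domains. No convexity, symmetry or analyticity is assumed, and the boundary may have any topology. The only data used are the heat invariants. We design a perturbation of the boundary that is extremal for these invariants, so that any domain with the same invariants must carry a copy of it near a single point. We then compare the curvatures underneath the two copies. Along the way, we obtain multilinear bounds for the heat invariants that are uniform in the order.

*Keywords:* inverse spectral problem; heat invariants; generic uniqueness.

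## 1. Introduction

We study the problem of recovering a bounded open set $\Omega\subset\mathbb R^n$, with smooth boundary $\Sigma$, from the eigenvalues $\lambda_j$ of its Dirichlet Laplacian. Throughout, $d=n-1\ge2$. The eigenvalues determine the *heat invariants* $a_l(\Sigma)$ through
$$\sum_j e^{-t\lambda_j}\sim(4\pi t)^{-n/2}|\Omega|+\sum_{l\ge0}a_l(\Sigma)\,t^{(l-d)/2},\qquad t\downarrow0 .$$
Rigid motions, including reflections, do not change these data, so the object to recover is the congruence class of $\Omega$. This is Kac's problem [12]. It has a negative answer for some domains with corners [5, 17]. A standing question is whether the answer is positive generically; see the introduction of [21].

Fix a closed connected $d$-manifold $X$ that embeds in $\mathbb R^n$. Its smooth embeddings, with the $C^\infty$ topology, form a Baire space $\mathrm{Emb}(X)$. Each embedding $f$ bounds a domain $\Omega_f$.

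**Theorem 1.1.** *Let $n\ge3$. There is a residual set of $f\in\mathrm{Emb}(X)$ with the following property. If $\Omega'\subset\mathbb R^n$ is any bounded open set with smooth boundary and $a_l(\partial\Omega')=a_l(f(X))$ for all $l$, then $\Omega'$ is congruent to $\Omega_f$. In particular, $\Omega_f$ is determined by its Dirichlet spectrum among all smooth bounded domains.*

The usual route to such a result goes through periodic billiard orbits. It meets two obstacles here. The competitor $\Omega'$ is arbitrary, so its orbits may be degenerate. Also, one orbit sees the boundary at finitely many points only. The heat invariants are available for every competitor, but they are averages, and they do not determine every domain: sliding a bump along a flat face preserves all of them.

We turn these averages into pointwise information by adding two small waves to the boundary.

- The *tag* focuses at a chosen point. Invariants of fixed order record the mean and variance of the normal curvature along its rays. A competitor could imitate these numbers with a wave spread over many points.
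- The *probe* rules this out. Its cubic interaction with the tag is as large as a sharp inequality permits, and invariants of large order record that interaction.

Section 2 expands the invariants and defines the perturbation. Section 3 shows that a competitor must reproduce it. Section 4 recovers the curvature at the focus, and then the hypersurface. The calculations behind Sections 2 and 3 are in the appendices.

### Related work

For $n\ge3$, balls are spectrally determined by the isoperimetric inequality. Hezari and Zelditch [8] proved that analytic domains with the symmetries of an ellipsoid, subject to conditions on a bouncing ball orbit, are determined within that class. We know of no published result that gives a dense set of spectrally determined domains. See [2, 21] for surveys.

In the plane, Zelditch [20] treated generic analytic domains with one symmetry, again within that class. Watanabe's ovals [18] and nearly circular ellipses [9] are determined among all smooth domains. Wolpert [19] proved generic determination in the finite-dimensional family of hyperbolic surfaces.

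Controlling derivatives of the boundary by the leading quadratic terms of the heat invariants is an idea of Melrose [14]. Berry and Howls [1] studied these invariants at large order. Closest in technique is work of Zhou [22], who showed that analyticity is audible among strictly convex plane domains. That proof combines Cauchy estimates for multilinear symbols of the Marvizi–Melrose invariants with a bootstrap in the radius of analyticity. Lemma 2.1 and the first step of Proposition 3.2 are counterparts for heat invariants. Section 4.2 uses Cartan's method of equivalence [15].

## 2. Heat invariants approach

### 2.1 Invariant polynomials of the curvature

Let $\nu$ be the inward normal, $\mathrm{II}$ the second fundamental form and $H=\operatorname{tr}\mathrm{II}$. For a unit tangent vector $\omega$, put
$$k(\omega)=\mathrm{II}(\omega,\omega),\qquad \dot k(\omega)=\nabla\mathrm{II}(\omega,\omega,\omega).$$
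Thus $\dot k$ is the derivative of $k$ along the geodesic flow $\varphi_s$.

On a hypersurface $S$, we write $P=\sqrt{\Delta_S}$, and $S_\rho$ is the normal graph of a function $\rho$. Unmarked norms are $L^2$ norms. For a function $F$ on unit vectors, $\mathrm{Op}(F)$ is a symmetric operator of order zero with principal symbol $F$.

Each $a_l$ is the integral of a universal $O(d)$-invariant polynomial of weight $l$ in the tensors $\nabla^i\mathrm{II}$, where $\nabla^i\mathrm{II}$ has weight $i+1$ [3]. In particular, reversing $\nu$ multiplies $a_l$ by $(-1)^l$, and $a_0$ gives the area. For $r\ge d+4$, set
$$I_r=\Gamma\!\left(\tfrac{r-d-2}2\right)a_{r-2},\qquad A_r=\frac{2I_r}{c_{\lfloor r/2\rfloor}},\qquad c_j=\frac{(-1)^j\,\Gamma(j-1-\frac d2)\,B(j-\frac12,j-\frac12)}{(4\pi)^{d/2+1}\,j!}.$$
The invariant $A_r$ scales as $(\text{length})^{d+2-r}$.

First consider the hypersurface $x\mapsto(x,0)+u(x)$, with $u\in C_c^\infty(\mathbb R^d,\mathbb R^n)$. The Taylor series of $A_r$ in $u$ converges when $\nabla u$ is small. Its term of degree $m\ge2$ has a symmetric Fourier symbol $p_{r,m}$, defined on $\xi_1+\dots+\xi_m=0$.

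**Lemma 2.1.** *Put $\lambda=\frac12\sum_i|\xi_i|$. There is $C=C(d)$ such that, for each $i_0$,*
$$|p_{r,m}(\xi_1,\dots,\xi_m)|\le r^{Cm}\lambda^{r-1}\prod_{i\ne i_0}|\xi_i| .$$

**Lemma 2.2.** *For $u=(0,\rho)$, the quadratic term of $A_{2j}$ is $\||D|^j\rho\|^2$. The cubic term of $A_{2j+1}$ has symbol $\kappa_j\Phi_{j+1}(|\xi_1|^2,|\xi_2|^2,|\xi_3|^2)$, where $j^{-C}\le|\kappa_j|\le j^C$. Here $\Phi_i$ is a symmetric homogeneous polynomial of degree $i$, and*
$$\Phi_i(0,x,y)=(y-x)^2\int_0^1\big(x+\sigma(y-x)\big)^{i-2}\sqrt{\sigma(1-\sigma)}\,d\sigma. \tag{2.1}$$
*The absolute coefficients of its monomials of degree $l$ in the first variable sum to at most $C$ if $l=0$, and to at most $i^{-2}(Ci)^l/l!$ if $l\ge1$.*

On a curved $S$, the quadratic term of $A_r(S_\rho)$ is $Q_r(\rho)=\langle L_r\rho,\rho\rangle$. Here $L_r$ is a universal differential operator whose terms of order $r-l$ have coefficients of weight $l$.

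**Lemma 2.3.** *There is $j_0$ such that the following hold for $j\ge j_0$.*

*(a) The principal symbol of $L_{2j+1}$ is a nonzero multiple of $(k+\varpi(j)H)|\xi|^{2j}$, where $\varpi$ is a rational function vanishing at infinity.*

*(b) $L_{2j}-P^{2j}$ has order $2j-2$ and principal symbol $F_j|\xi|^{2j-2}$, where*
$$F_j=\gamma_0\,j^3k^2+j^2G_2+jG_1+G_0+\int_0^1y^{j-j_0}G(y)\,dy,\qquad\gamma_0\neq0 .$$
*The $G_i$ and $G(y)$ are invariant polynomials in $(\mathrm{II},\xi/|\xi|)$, quadratic in $\mathrm{II}$, with bounded coefficients.*

*Proofs.* See Appendix A.

### 2.2 Expansion around a curved hypersurface

Let $\varepsilon_1=1/(2000d)$. Choose $\varepsilon_0$ small, then $r_1$ large, then $K_0$ large and even, all depending only on $d$. The main parameter is $M\to\infty$, and $N$ is the even integer nearest to $M^{\varepsilon_0}$.

We write $U\lesssim V$ if $U\le N^CV$ for large $M$, with $C$ depending on $d$ but not on $\varepsilon_0$. We take $\varepsilon_0$ so small that all these losses stay below $M^{\varepsilon_1/10}$. The notation $\widetilde O$ allows powers of $\log M$.

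Let $\mathcal C(L)$ consist of the smooth boundaries of diameter at most $L$ and reach at least $1/L$ that satisfy $|\nabla^i\mathrm{II}|\le L$ for $i\le K_0$. Every competitor belongs to some $\mathcal C(L)$.

A *base* is a hypersurface, possibly depending on $M$, with two properties:

- its diameter and inverse reach are uniformly bounded;
- its local graph functions extend holomorphically to distance $\asymp M^{-1/2}$, with bounded derivatives up to order $K_0-2$.

A function $\rho$ on a base is *small* if $\|\rho\|_{C^{K_0/2}}\le M^{-K_0/5}$.

Every member of $\mathcal C(L)$ is the graph of a small function over a base. To see this, take a smooth truncation of its signed distance. Convolve it at scale $M^{-1/2}$ with a kernel whose Fourier transform is smooth, compactly supported and equal to $1$ near $0$. The nearby zero set is a base, by the holomorphic implicit function theorem.

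For $\tau\in[M^{-1},M^{-2/3}]$, we say that we use *dilated units* when all lengths are divided by $\tau$. In these units, Appendix B gives a partition of unity $(\chi_\alpha)$ on the base, with supports of diameter $\lesssim1$. For $\vartheta\in[0,1]$ and fixed even $q\ge q_0:=2d+4$, put
$$W_q(\lambda)=(1+\lambda)^q\Big(1+\frac{\vartheta\lambda}{N^2}\Big)^{N^2},\qquad\|\rho\|_q=\|W_q(P)\rho\|,\qquad[\rho]=\max_\alpha\|\chi_\alpha\rho\|_{q_0}.$$
For every fixed positive integer power $W$ of $W_q$, the partition satisfies
$$\sum_\alpha\|W(P)(\chi_\alpha u)\|^2\lesssim\|W(P)u\|^2. \tag{2.2}$$

**Proposition 2.4.** *Use dilated units. Let $p=\sum p_r\lambda^r$ be a real polynomial with $\sum|p_r|\lambda^r\le W_q(\lambda)^2$ for $\lambda\ge0$. Put $A_p=\sum_{r\ge r_1}p_rA_r$, and define $Q_p$ likewise. Let $\rho$ be small on a base $S$, with $[\rho]\le M^{-1/10}$.*

*(a) $|A_p(S_\rho)-Q_p(\rho)|\lesssim[\rho]\,\|\rho\|_q^2+M^{-100}$.*

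*(b) If $p$ is even, then $|A_p(S_\rho)-\langle p(P)\rho,\rho\rangle|\lesssim(\tau+[\rho])^2\|\rho\|_q^2+M^{-100}$.*

*(c) If $p$ is odd, then $|A_p(S_\rho)-T(\rho,\rho,\rho)|\lesssim(\tau+[\rho]^2)\|\rho\|_q^2+M^{-100}$, for a trilinear form $T$ with*
$$|T(u_1,u_2,u_3)|\lesssim\sum_{\rm cyclic}[u_1]\,\|u_2\|_q\|u_3\|_q .$$

*(d) Suppose that $p=c\lambda^{2N+1}$ and that $u_i$ has spectrum in $[0,\lambda_i]$, where $1\le\lambda_i\le2N$. Let $P_i$ act on $u_i$, and let $\Phi^+$ be $\Phi$ with absolute coefficients. Then*
$$\Big|T(u_1,u_2,u_3)-c\kappa_N\!\int_S\Phi_{N+1}(P_1^2,P_2^2,P_3^2)\,u_1u_2u_3\Big|\lesssim\tau^2|c|\,\Phi^+_{N+1}(\lambda_1^2,\lambda_2^2,\lambda_3^2)\prod_i\|u_i\| .$$

*Proof.* See Appendix B.

### 2.3 The tag and the probe

We return to the original units. Let $w$ be large and fixed as $M\to\infty$. Call a real polynomial $v$ *admissible* if $\deg v\le2$ and $v\ge1$ on $\mathbb R$.

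Given a unit vector $\omega$ on a base, let $\gamma(s;\omega)$ be the decaying solution of
$$-\gamma''+v\big(k(\varphi_{s/w}\omega)\big)\gamma=\delta_0 .$$
Then $0<\gamma\le\frac12e^{-|s|}$. Put $\tilde\gamma(s)=\chi(s/w)\gamma(s)$, where $\chi$ is a fixed even cutoff, equal to $1$ near $0$ and supported well inside the injectivity radius.

For $\theta\in(0,\pi/2)$, let $\langle\cdot\rangle_{\omega,\theta}$ be the average over the *ring* of unit vectors at angle $\theta$ from $\omega$. For admissible $v$ and $\bar v$, define
$$\Gamma_v(\omega,\theta)=\langle\gamma(0)\rangle_{\omega,\theta},\qquad E_{v,\bar v}(\omega,\theta)=\Big\langle\int(\partial_s\tilde\gamma)^2+\bar v(k\circ\varphi_{s/w})\,\tilde\gamma^2\,ds\Big\rangle_{\omega,\theta}.$$

A *source* is a pair $(\omega,g)$, where $\|g\|_{L^2(\mathbb R)}\le1$, $\operatorname{supp}g\subset[-N/M,N/M]$, and $\hat g=O(M^{-10})$ outside an interval $M(1+o(1))$. With $R=M/\cos\theta$, put
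$$\ell_{\omega,g}(u)=\operatorname{Re}\int u(\exp s\omega)\,\overline{g(s)}\,ds,\qquad\mathcal E_v(u)=w^{-2}\|(P-R)u\|^2+\langle\mathrm{Op}(v(k))u,u\rangle .$$

**Lemma 2.5.** *There are a constant $C_\theta>0$ and numbers $e_w\to0$, independent of $v$ and $\theta$, such that the following hold with $Z=C_\theta wM^{d-2}$.*

*(a) For every source and every real $u$ with spectrum in $R(1+o(1))$,*
$$|\ell_{\omega,g}(u)|\le\sqrt Z\,\big(\sqrt{\Gamma_v}+e_w+o(1)\big)\,\mathcal E_v(u)^{1/2}.$$

*(b) If $\|g\|=1$, there is a real $u$ with spectrum in $|\lambda-R|\le M^{1/4}$ such that $\ell_{\omega,g}(u)=\sqrt Z(\Gamma_v+o(1))$ and $\mathcal E_{\bar v}(u)=E_{v,\bar v}+o(1)$ for every admissible $\bar v$.*

*Proof.* See Appendix C.

Now fix an analytic hypersurface $S$, a unit vector $\omega$ on it, and an integer $K\ge K_0$. Set
$$\delta=M^{-K},\quad\mu=\big(K-\tfrac{d+1}2-0.9\big)\log M,\quad\tau=\frac\mu M,\quad\beta=\frac{\delta M^{(d-1)/2}}\tau,\quad\eta=N^{-1/(100d)}.$$
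These choices give
$$\mu\beta e^\mu=M^{-0.9}. \tag{2.3}$$
Fix $\theta_0>0$ with $K(1/\cos\theta_0-1)\le\varepsilon_0$. A *design* consists of $w$, distinct angles $\theta_1,\dots,\theta_m\in(0,\theta_0)$, admissible polynomials $v_i$, and weights $\alpha_i>0$. Put $R_i=M/\cos\theta_i$.

**The tag.** Fix a nonzero real $g_*\in C_c^\infty(\mathbb R)$, and let $g$ be the normalized multiple of $e^{iMs}g_*(\eta^6s/\tau)$. Let $t_i$ be a multiple of the function in Lemma 2.5(b) for $(\theta_i,v_i)$, scaled so that
$$\ell_{\omega,g}(t_i)=\alpha_i\,\delta M^{(d-2)/2}. \tag{2.4}$$
Then $\|t_i\|\asymp\delta$. The tag is $t=\sum_it_i$.

**The probe.** The infimum of $\|u\|\|u'\|$ over functions on $\mathbb R$ with $u(0)=1$ is $1$, attained by $e^{-|s|}$. So we can choose a real $a_*\in C_c^\infty(\mathbb R)$, equal to $1$ near $0$, with $\|a_*\|\|a_*'\|\le1+1/w$. Fix a nonzero real $\psi\in C_c^\infty(\mathbb R^{d-1})$. In dilated units, in the graph chart where $\omega=e_1$, put
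$$a^\circ=\cos(Nx_1)\,a_*(\eta^8x_1)\,\psi(N^{1/4}x_\perp),\qquad b^\circ=\cos((N+\mu)x_1)\,g_*(\eta^6x_1)\,\psi(N^{1/4}x_\perp).$$
Project them onto the spectral intervals $|\lambda-N|\le\eta$ and $|\lambda-N-\mu|\le\eta$. Let $a$ and $b$ be the positive multiples of these projections with
$$\|a\|=M^{-2}/W_{q_1}(N),\qquad\|b\|=e^{-\mu}\|a\|,\qquad\text{where }q_1=q_0+2m,\ \vartheta=1 .$$
Applying $P^2-N^2$ to $a^\circ$ and $P^2-(N+\mu)^2$ to $b^\circ$ gives
$$\|(P-N)a\|\le(1+o(1))\,\eta^8\frac{\|a_*'\|}{\|a_*\|}\|a\|,\qquad\|(P-N-\mu)b\|=O(\eta^6)\|b\|. \tag{2.5}$$

The full perturbation is $\rho=t+a+b$. The probe is $O(M^{-\infty})$ in every fixed $C^l$ norm. Hence $\rho$ is small, and $\rho\to0$ in $C^{\lfloor K/2\rfloor}$.

## 3. Stability of the perturbation

Throughout this section, $\Sigma'\in\mathcal C(L)$ depends on $M$ and satisfies
$$|A_r(\Sigma')-A_r(S_\rho)|\le e^{-M}\qquad(d+4\le r\le M). \tag{3.1}$$
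Write $\Sigma'=S'_{\rho'}$, with $S'$ a base and $\rho'$ small. Each operator acts on the base where its argument lives. We pass to subsequences in $M$ freely.

### 3.1 Invariants of fixed order

Let $t_i'$ be the spectral part of $\rho'$ in $|\lambda-R_i|\le1/\tau$, and let $t'=\sum_it_i'$.

**Proposition 3.1.** *For $l=0,1,2$, we have $\langle\mathrm{Op}(k^l)t_i',t_i'\rangle=\langle\mathrm{Op}(k^l)t_i,t_i\rangle+o(\delta^2)$. Moreover,*
$$\|(P-R_i)t_i'\|^2\le\|(P-R_i)t_i\|^2+C_L\|t_i\|^2+o(\delta^2),$$
*where $C_L$ depends on $L$ and $S$ but not on the design.*

*Proof.* Fix a large $r$, and let $q$ be even with $r\le2q\le r+3$. Apply Proposition 2.4(a) with $p=\lambda^r$, $\vartheta=0$ and dilation scale $M^{-2/3}$. In the original units,
$$A_r(S'_{\rho'})=Q_r(\rho')+O\big(M^{r-2q-40}\|(M^{2/3}+P)^q\rho'\|^2+M^{2r/3}\big),$$
and the same holds for $\rho$.

On a base, coefficients of weight at most $3$ are bounded, and those of weight $l\ge3$ are $O(M^{(l-3)/2})$. Taking $r=2q$ and using (3.1) therefore gives $\|P^q\rho'\|=O(\delta M^q)$. By interpolation this holds for all large $q$. Consequently, for every large fixed $r$,
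$$Q_r(\rho')=Q_r(\rho)+O(\delta^2M^{r-3}), \tag{3.2}$$
and the terms of weight at least $3$ in $Q_r$ contribute $O(\delta^2M^{r-3})$.

Let $x_i=R_i^2/M^2$. Let $\mathfrak m'$ be the spectral measure of $P^2/M^2$ for the vector $\rho'/\delta$. Put
$$\Pi(x)=x^{j_1}\prod_i(x-x_i)^2,$$
with $j_1$ large. By (3.2) and Lemma 2.3(b), the positive measure $M^2\Pi\,\mathfrak m'$ has bounded moments of every order. So for large $j$, the mass of $x^j\mathfrak m'$ outside the bands that define $t'$ is $O(\mu^2/M^2)$.

We may assume that $M^2\Pi\,\mathfrak m'$ converges to a measure $\mathfrak n'$, together with all its moments. We may also assume that $\delta^{-2}\langle\mathrm{Op}(F)t'_i,t'_i\rangle\to\sigma_i'(F)$ for the finitely many invariants $F$ involved. Define $\mathfrak n$ and $\sigma_i$ from $\rho$ in the same way, and put $d_i=\sigma_i'-\sigma_i$.

The leading terms of (3.2), for even and for odd $r$, give
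$$\sum_ix_i^j\,d_i(1)=0,\qquad\sum_ix_i^j\big(d_i(k)+\varpi(j)\,d_i(H)\big)=0$$
for all large $j$. Distinct exponentials are linearly independent over the rational functions, and $\varpi(\infty)=0$. Hence $d_i(1)=d_i(k)=0$.

The next term for even $r$ gives, for every polynomial $\phi$ with $\Pi\phi=\sum_j\phi_jx^j$,
$$\int\phi\,d(\mathfrak n'-\mathfrak n)=-\sum_i\sum_j\phi_j\,x_i^{j-1}\,d_i(F_j). \tag{3.3}$$
Recall that $\Pi$ has a double zero at each $x_i$. By Lemma 2.3(b), the right side of (3.3) pairs $\phi$ with a compactly supported distribution. This distribution consists of an integrable function, atoms at the $x_i$, and nonzero multiples of $d_i(k^2)\delta'_{x_i}$.

The moments of $\mathfrak n'$ thus grow at most exponentially. So $\mathfrak n'$ has compact support, and (3.3) is an identity of distributions. Its left side is a measure, which forces $d_i(k^2)=0$. Comparing atoms now gives
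$$(\mathfrak n'-\mathfrak n)(\{x_i\})=-x_i\Pi''(x_i)\,d_i(G_2).$$
On the other hand,
$$\mathfrak n'(\{x_i\})\ge2x_i\Pi''(x_i)\limsup\delta^{-2}\|(P-R_i)t_i'\|^2,$$
with equality for $\mathfrak n$ and $t_i$. Since $|d_i(G_2)|\le2C_L\sigma_i(1)$, the proposition follows. ∎

We use two consequences. First, for every admissible $\bar v$,
$$\mathcal E_{\bar v}(t_i')\le\big(1+C_L/w^2+o(1)\big)\,\mathcal E_{\bar v}(t_i). \tag{3.4}$$
Second, a function with spectrum in $[\lambda,\lambda+1]$ satisfies $\|u\|_\infty\le C\lambda^{(d-1)/2}\|u\|$ [10]. Summing over unit intervals by Cauchy–Schwarz gives, in dilated units,
$$\|t'\|=\widetilde O(\beta M^{1/2}),\qquad\|F(P)t'\|_\infty\le C\beta\sup|F|, \tag{3.5}$$
where the supremum is over the spectrum of $t'$. The same bounds hold for $t$.

### 3.2 Invariants of large order

We now use dilated units. Let $a'$ and $b'$ be the spectral parts of $\rho'$ in $|\lambda-N|\le\eta^{1/2}$ and $|\lambda-N-\mu|\le\eta^{1/2}$.

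**Proposition 3.2.** *We have $\|a'\|\sim\|a\|$ and $\|b'\|\sim\|b\|$, and (2.5) holds for $a',b'$. Moreover,*
$$\int_{S'}t'a'b'=\int_St\,a\,b+\widetilde O(\eta^6)\,\beta\|a\|\|b\|.$$

*Proof.* **Step 1: weighted bounds.** By the choice of $\theta_0$, we have $W_q\lesssim e^\mu$ on the bands of the tag. So (2.3) and (3.5) give $\|t\|_q,\|t'\|_q\lesssim M^{-0.4}$ for every $q$, and $\|\rho\|_{q_1}\lesssim M^{-0.4}$.

Let $p_q$ be the even part of $W_q^2$. It lies between $W_q^2/2$ and $W_q^2$. Consider $y(\vartheta)=\|\rho'\|_{q_0}$, which is continuous in $\vartheta$ and satisfies $y(0)\le M^{-50}$. Whenever $y\le M^{-0.2}$, Proposition 2.4(b) for $p_{q_0}$, together with (2.2) and (3.1), gives
$$y^2\lesssim M^{-0.8}+M^{-0.4}y^2 .$$
By continuity, $y(1)\lesssim M^{-0.4}$.

From now on $\vartheta=1$. Testing with $p_q$ gives $\|\rho'\|_q\lesssim\|\rho\|_q+M^{-50}$ for every $q$. Choose $q_2$ with $N^{q_2-q_1}\ge M^4$, and put $Y=W_{q_2}(N)\|a\|\ge M^2$. Then
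$$\|\rho'\|_{q_1}\lesssim M^{-0.4},\qquad\|\rho'\|_q\lesssim N^{q-q_2}Y\quad(q\ge q_2). \tag{3.6}$$

**Step 2: locating the tag.** Apply Hölder's inequality to the spectral measure of $\chi_\alpha t'$, and then use (2.2) and (3.5):
$$[t']\le\max_\alpha\|\chi_\alpha t'\|^{1-\varepsilon_1}\big\|W_{q_0}(P)^{1/\varepsilon_1}\chi_\alpha t'\big\|^{\varepsilon_1}\lesssim M^{-0.9+\varepsilon_1/2}. \tag{3.7}$$
The same holds for $t$.

Let $\pi(\lambda)=\prod_i(\lambda^2-\tau^2R_i^2)$. Then $|\pi|\ge1$ off the bands of $t'$. The bands of $t$ have width $O(\tau M^{1/4})$, so $\|\pi(P)\rho\|_{q_0}\lesssim M^{-1.15}$. Testing with $\pi^2p_{q_0}$, for which we may take $q=q_1$, gives
$$\|\rho'-t'\|_{q_0}\lesssim M^{-1.15}+\big(M^{-0.85}+\|\rho'-t'\|_{q_0}\big)M^{-0.4}.$$
Hence
$$\|\rho'-t'\|_{q_0}\lesssim M^{-1.15},\qquad[\rho]+[\rho']\le M^{-0.85}. \tag{3.8}$$

**Step 3: locating the probe.** Put
$$Z_1=\frac{\lambda^2-N^2}{2N},\qquad Z_2=\frac{\lambda^2-(N+\mu)^2}{2N},\qquad i=\Big\lfloor\frac1{10\varepsilon_0}\Big\rfloor .$$
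Expand $(Z_1Z_2)^{2i}$ in powers of $\lambda/N$. Its coefficients are $O(N^{4i})=O(M^{0.4})$. Multiply each power by $p_{q_2}$ and apply Proposition 2.4(b), using (3.6) and (3.8). Since $|Z_1Z_2|=\widetilde O(\eta)$ on the spectra of $a$ and $b$, we obtain
$$\|(Z_1Z_2)^i(P)\rho'\|_{q_2}\lesssim(\eta^i+M^{-0.65})Y .$$
Off the bands of $a'$ and $b'$ we have $|Z_1Z_2|\ge\eta^{1/2}$. Up to a factor $N$, we also have $\eta^{i/2}=M^{-\varepsilon_1}$. Therefore
$$\|\rho'-a'-b'\|_{q_2}\lesssim M^{-\varepsilon_1}Y. \tag{3.9}$$

**Step 4: the norms of the probe.** For $|r-2N|\le100$ and all $\lambda\geq0$,
$$(\lambda/N)^r=O\big(W_{q_2}(\lambda)^2/W_{q_2}(N)^2\big). \tag{3.10}$$
Indeed, $2\log W_{q_2}(Ne^x)-rx$ is convex in $x$. Its derivative at $0$ is $O(1)$, and its second derivative is at least $cN$ on $[-1,1]$.

Take $p=(\lambda/N)^{2N}Z_1^{2l}Z_2^{2l'}$ with $l+l'\le21$. By Proposition 2.4(b), (3.9) and (3.10),
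$$\langle p(P)(a'+b'),a'+b'\rangle=\langle p(P)(a+b),a+b\rangle+O(M^{-\varepsilon_1})\|a\|^2 .$$
The factors of $p$ behave as follows.

- On the band of $a'$: $(\lambda/N)^{2N}\sim1$, $Z_2\sim-\mu$, and $Z_1\sim\lambda-N=O(\eta^{1/2})$.
- On the band of $b'$: $(\lambda/N)^{2N}\sim e^{2\mu}$, $Z_1\sim\mu$, and $Z_2\sim\lambda-N-\mu=O(\eta^{1/2})$.

The choice $(l,l')=(0,0)$ gives $\|a'\|+e^\mu\|b'\|=O(\|a\|)$. The choices $(0,20)$ and $(20,0)$ then give $\|a'\|\sim\|a\|$ and $\|b'\|\sim\|b\|$. The choices $(1,20)$ and $(20,1)$ give (2.5) for $a',b'$, because the other band contributes a relative $\widetilde O(\eta^{20})=o(\eta^{16})$.

**Step 5: the cubic interaction.** Take $p=(\lambda/N)^{2N+1}$. By Proposition 2.4(c) and (3.10), the values $T(\rho',\rho',\rho')$ and $T(\rho,\rho,\rho)$ differ by $\lesssim M^{-1}\|a\|^2$.

Split $\rho'$ into $t'$, $a'+b'$ and the remainder. The last two pieces have $[\,\cdot\,]\lesssim M^{-1.15}$ by (3.8). The first and last have $\|\cdot\|_{q_2}\lesssim M^{-\varepsilon_1}Y$ by (3.9). With (3.7), this shows that every term is
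$$\lesssim M^{-0.9-\varepsilon_1/2}\|a\|^2, \tag{3.11}$$
except those with one factor $t'$ and two factors from $\{a',b'\}$.

Apply Proposition 2.4(d) to these remaining terms. Its errors satisfy (3.11). By Lemma 2.2 and (3.5), the terms $(t',a',a')$ and $(t',b',b')$ are $\lesssim\beta\|a\|^2$, so they satisfy (3.11) too. There remain six equal terms $(t',a',b')$.

By (2.1),
$$\Phi_*:=\Phi_{N+1}\big(0,N^2,(N+\mu)^2\big)\asymp\mu^{1/2}N^{2N}e^{2\mu}.$$
By Lemma 2.2 and (3.5), the monomials that involve the first variable contribute $\widetilde O(N^{-1})\Phi_*\beta\|a\|\|b\|$. Also by (2.1), the function $\Phi_{N+1}(0,(N+y_1)^2,(N+\mu+y_2)^2)$ is $\widetilde O(\Phi_*)$ on the complex unit bidisc. Expanding it in a Taylor series and using (2.5) gives
$$\int\Phi_{N+1}(P_1^2,P_2^2,P_3^2)\,t'a'b'=\Phi_*\Big(\int t'a'b'+\widetilde O(\eta^6)\beta\|a\|\|b\|\Big).$$
The same reduction applies to $\rho$. Finally, (2.3) gives $\mu e^{2\mu}\beta\|a\|\|b\|=M^{-0.9}\|a\|^2$, and $|\kappa_N|\ge N^{-C}$. So the errors (3.11) are absorbed in the stated error. ∎

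### 3.3 Concentration at a single point

Put $\mathcal N=\eta^4(\|a_*'\|/\|a_*\|)^{1/2}\|a\|\|b\|$. In the next lemma, the integrals and $\mathcal N$ are in dilated units, and $\ell$ is in the original units.

**Lemma 3.3.** *There is a source $(\omega',g')$ on $S'$ such that, up to errors $\widetilde O(\eta^5)\beta\|a\|\|b\|$,*
$$\Big|\int t'a'b'\Big|\le(1+o(1))\,\tau^{-3/2}\ell_{\omega',g'}(t')\,\mathcal N,\qquad\int t\,a\,b=(1+o(1))\frac{\tau^{-3/2}\ell_{\omega,g}(t)\,\mathcal N}{(\|a_*\|\|a_*'\|)^{1/2}} .$$

*Proof.* See Appendix D.

**Corollary 3.4.** *There is a unit vector $\omega'$ on $S'$ such that, for all admissible $\bar v_1,\dots,\bar v_m$,*
$$\sum_i\alpha_i\,\frac{\big(\sqrt{\Gamma_{\bar v_i}(\omega',\theta_i)}+e_w\big)\sqrt{E_{v_i,\bar v_i}(\omega,\theta_i)}}{\Gamma_{v_i}(\omega,\theta_i)}\ \ge\ \Big(1-\frac{C'_L}w\Big)\sum_i\alpha_i-o(1).$$
*The constant $C_L'$ does not depend on the design.*

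*Proof.* By (2.4), $\tau^{-3/2}\ell_{\omega,g}(t)\,\mathcal N\asymp\mu^{-1/2}\eta^4\beta\|a\|\|b\|$. This dominates the errors in Proposition 3.2 and Lemma 3.3. Hence
$$\sum_i\ell_{\omega',g'}(t_i')\ge\big(1-1/w-o(1)\big)\sum_i\ell_{\omega,g}(t_i).$$
Bound each term on the left by Lemma 2.5(a) and (3.4). Then evaluate $\mathcal E_{\bar v_i}(t_i)$ by Lemma 2.5(b). ∎

## 4. Recovering the hypersurface

### 4.1 Curvature along one direction

For unit vectors $\omega,\omega'$ on two hypersurfaces, define
$$\operatorname{dist}(\omega,\omega')=\min_U\|\mathrm{II}-U^*\mathrm{II}'\|+\big||\dot k(\omega)|-|\dot k(\omega')|\big|,$$
where $U$ ranges over linear isometries of the tangent spaces with $U\omega=\omega'$. We say that $\omega$ and $\omega'$ *match* if this distance is zero.

**Proposition 4.1.** *For a residual set of $f$, the following holds. If $\Sigma'$ has the same heat invariants as $f(X)$, then every unit vector of $f(X)$ has a match on $\Sigma'$.*

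*Proof.* Fix $L$, a number $\epsilon>0$ and a direction in $TX$. Call $f$ *bad* if some $\Sigma'\in\mathcal C(L)$ has the same invariants as $f(X)$ and has no unit vector within distance $\epsilon$ of that direction. It suffices to show that the bad set is nowhere dense. We can then take countably many $L$, $\epsilon$ and directions, and use compactness of $\Sigma'$.

Suppose that the bad set is dense in an open set. That open set contains an embedding with analytic image $S$, together with a $C^{\lfloor K/2\rfloor}$ neighbourhood of it, for some $K\ge K_0$. Let $\omega$ be the chosen direction on $S$. For any design and any large $M$, there are bad embeddings arbitrarily close to $S_\rho$. Their competitors satisfy (3.1), so Corollary 3.4 applies.

Let $M\to\infty$ and then $w\to\infty$, along subsequences. Let $B$ be the matrix of $\mathrm{II}$ in an orthonormal frame that starts with $\omega$, and let $h=\dot k(\omega)$. Let $B'$ and $h'$ be the limits of the same quantities at $\omega'$. Put
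$$\zeta=\lim w\big(k(\omega')-k(\omega)\big)\in[-\infty,\infty].$$
The triple $(B',h',\zeta)$ lies in the compact set $\mathcal K$ defined by $|B'|,|h'|\le L$ and by distance at least $\epsilon$ from $(B,h)$. This set does not depend on the design.

We use three kinds of terms. Write $\hat k=w(k-k(\omega))$.

**(I)** Take $\theta$ fixed and $v=\bar v=1+(k-y)^2$. The ratio in Corollary 3.4 tends to $\sqrt{F_{B'}/F_B}$, where
$$F_B(\theta,y)=\tfrac12\big\langle(1+(B(u,u)-y)^2)^{-1/2}\big\rangle_{e_1,\theta}.$$
As $Y\to\infty$, the integral $\int_{-Y}^Y(F_{B'}-F_B)\,dy$ tends to $0$ uniformly. Hence, uniformly on $\mathcal K$,
$$\int_0^{\theta_0}\!\!\int_{-Y}^YF_B\Big(\sqrt{F_{B'}/F_B}-1\Big)dy\,d\theta\ \longrightarrow\ \Psi_1:=-\frac12\int_0^{\theta_0}\!\!\int_{\mathbb R}\big(\sqrt{F_{B'}}-\sqrt{F_B}\big)^2dy\,d\theta\le0 .$$

Suppose $\Psi_1=0$. The Fourier transform of $(1+y^2)^{-1/2}$ is positive. So $B(u,u)$ and $B'(u,u)$ have the same law on every ring with $\theta<\theta_0$. The moments of these laws are trigonometric polynomials in $\theta$, so the laws agree on all rings.

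Integrating against a Gaussian, with weights $1$ and $u_1^2$, shows that $\det(1-zB)$ and $\langle(1-zB)^{-1}e_1,e_1\rangle$ are the same for $B$ and $B'$. Thus $B'$ is conjugate to $B$ by an orthogonal matrix that fixes $e_1$.

For the other two kinds, let $\mathfrak g(V)$ be the value at $(0,0)$ of the Green function of $-\partial_s^2+V(s)$. On rings of angle $O(w^{-2})$, the function $\hat k\circ\varphi_{s/w}$ tends to $hs$ on $S$, and to $h's+\zeta$ on the competitor.

**(II)** Take $\theta=w^{-2}$, $v=1$ and $\bar v=1+c(\hat k-y)^2$, with $c\ge0$. The ratio tends to
$$2\,\mathfrak g\big(1+c(h's+\zeta-y)^2\big)^{1/2}\Big(\frac12+\frac c4\int(hs-y)^2e^{-2|s|}ds\Big)^{1/2}.$$
This is $0$ if $c>0$ and $\zeta=\pm\infty$. Let $1+\Psi_2$ be its infimum over $c$ and $y$. Then $\Psi_2$ is upper semicontinuous, and the choice $c=0$ shows that $\Psi_2\le0$.

If $\Psi_2=0$, differentiation at $c=0$ gives
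$$\int(h's+\zeta-y)^2e^{-2|s|}ds\le\int(hs-y)^2e^{-2|s|}ds\qquad\text{for all }y .$$
Hence $\zeta=0$ and $|h'|\le|h|$.

**(III)** Take $\theta=2w^{-2}$ and $v=\bar v=1+(1+c_*\hat k)^2$. The ratio tends to
$$1+\Psi_3=\Big(\mathfrak g\big(1+(1+c_*(h's+\zeta))^2\big)\big/\mathfrak g\big(1+(1+c_*hs)^2\big)\Big)^{1/2},$$
which is continuous on $\mathcal K$. The function $x\mapsto\mathfrak g(1+(1+xs)^2)$ is smooth and even. Second-order perturbation theory gives
$$\mathfrak g\big(1+(1+xs)^2\big)=2^{-3/2}+2^{-5/2}\big(-\tfrac18+\tfrac5{32}\big)x^2+O(x^4).$$
So it is strictly increasing in small $|x|$. Fix $c_*>0$ so small that $\Psi_3<0$ whenever $\zeta=0$ and $|h'|<|h|$.

A point with $\Psi_1=\Psi_2=0$ and $\Psi_3\ge0$ would be a match, so there is no such point in $\mathcal K$. Thus $\Psi_1+\Psi_2$ has a negative maximum on $\mathcal K\cap\{\Psi_3\ge0\}$. For small $\alpha>0$, it follows that $\Psi_1+\Psi_2+\alpha\Psi_3$ has a negative maximum on all of $\mathcal K$.

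This remains true when $\Psi_1$ is replaced by a fine Riemann sum of the truncated integral in (I), with distinct angles. That sum, one term (II) of weight $1$, and one term (III) of weight $\alpha$ define a design for each large $w$. For these designs, Corollary 3.4 says that the same combination is nonnegative at some point of $\mathcal K$. This is a contradiction. ∎

### 4.2 From directions to congruence

Let $F\Sigma$ be the orthonormal frame bundle of $\Sigma$. Let $J_m$ send a frame to the Taylor polynomial of degree $m$ of the graph function of $\Sigma$ in that frame.

**Lemma 4.2.** *For a residual set of $f$, the hypersurface $\Sigma=f(X)$ has the following properties.*

*(i) On a dense open set, the principal curvatures are distinct and form local coordinates.*

*(ii) $J_m$ is an embedding for some $m\ge2$.*

*Proof.* Each failure is a semialgebraic condition on one jet or on a pair of jets. By multijet transversality [4], it suffices to count codimensions. In (i) the codimension is positive. In (ii) there are three ways to fail.

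- Two distinct points have congruent $m$-jets. Up to the action of $O(d)$, this imposes one condition for each Taylor coefficient.
- An $m$-jet is fixed by some $U\ne1$ in $O(d)$. Powers of a complex linear eigenform with eigenvalue different from $1$ show that this imposes at least $m/2-2$ conditions.
- $dJ_m$ has a kernel. Then a nonzero Killing field is tangent to $\Sigma$ to order $m$ at a point. If it does not vanish there, it prescribes the derivatives of the graph function in its direction. Otherwise it is a rotation about the normal that annihilates the Taylor polynomial. Either case imposes at least $m-1$ conditions.

The matrices and Killing fields range over spaces of fixed dimension. So all three codimensions exceed $2d$ for large $m$. ∎

*Proof of Theorem 1.1.* Let $\Sigma=f(X)$ satisfy Proposition 4.1 and Lemma 4.2, and let $\Sigma'=\partial\Omega'$. Denote the ordered principal curvatures by $\kappa$ and $\kappa'$.

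*Local congruence.* Take any open set on which $\kappa$ is a coordinate system with distinct entries. By Sard's theorem and compactness, we can shrink it to an open set $O$ such that $\kappa'^{-1}(\kappa(O))$ consists of finitely many sheets, each mapped diffeomorphically onto $\kappa(O)$.

At each $x\in O$ there are then only finitely many linear isometries $U$, from $T_x\Sigma$ to tangent spaces of $\Sigma'$, that carry $\mathrm{II}$ to $\mathrm{II}'$. After shrinking $O$, they depend smoothly on $x$.

By Proposition 4.1, every $\omega\in T_x\Sigma$ satisfies $\dot k(U\omega)^2=\dot k(\omega)^2$ for one of these $U$. A vector space is not a finite union of proper algebraic subsets, so a single $U$ works for all $\omega$. The tensor $\nabla\mathrm{II}$ is symmetric by the Codazzi equations. Hence $U^*\nabla\mathrm{II}'=\pm\nabla\mathrm{II}$. Replacing $U$ by $-U$ if necessary makes the sign positive.

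Finitely many closed sets cover $O$, so one smooth branch $U$ has this property on an open subset. Let $\phi$ be the corresponding map of base points, so that $\kappa'\circ\phi=\kappa$. In a principal frame, $d\kappa_i=\nabla\mathrm{II}(\cdot,e_i,e_i)$. Therefore $d\kappa'\circ U=d\kappa$, which gives $d\phi=U$.

Thus $\phi$ preserves both fundamental forms, and it is the restriction of a rigid motion. This happens near a dense set of points of $\Sigma$. By compactness,
$$J_{m+1}(F\Sigma)\subset J'_{m+1}(F\Sigma').$$

*Global congruence.* Let $\mathcal Z\subset F\Sigma'$ be the preimage of $J_{m+1}(F\Sigma)$. Since $J_m$ is an embedding, it has a smooth left inverse near its image. Composing this inverse with $J_m'$ gives a smooth map $\Psi$ from a neighbourhood of $\mathcal Z$ to $F\Sigma$, with $\Psi(\mathcal Z)=F\Sigma$.

The tautological and connection forms make up a canonical coframe on each frame bundle. In that coframe, $dJ_m$ is a universal function of $J_{m+1}$. So $\Psi$ preserves the coframe at every point of $\mathcal Z$. By the area formula,
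$$\operatorname{vol}\mathcal Z\ge\operatorname{vol}F\Sigma=\operatorname{vol}F\Sigma',$$
where the equality holds because $a_0$ determines the area. As $\mathcal Z$ is closed, $\mathcal Z=F\Sigma'$.

Now $\Psi$ preserves the coframe and $\mathrm{II}$ everywhere. It therefore preserves the Maurer–Cartan form of the Euclidean group, so it is a fixed rigid motion on each component. Each component of $\Sigma'$ is thus congruent to an open and closed subset of $\Sigma$, that is, to $\Sigma$. Equality of areas leaves exactly one component. ∎

## 5. Perspectives

We assumed that the boundary is connected. With cavities, heat invariants cannot suffice, since moving a cavity changes none of them. Locating the cavities would require other spectral data.

The theorem is generic in the sense of Baire. It does not decide whether a given domain is spectrally determined, and it does not exclude exceptional smooth isospectral pairs. A version for random perturbations of the boundary would be of interest.

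The Dirichlet condition enters only through Lemmas 2.1–2.3. It is natural to ask for their Neumann counterparts.

## Appendix A. Variations of the heat invariants

### A.1 Variational formulas

For $z>0$, let $\Lambda(z)$ send the boundary value of a solution of $(\Delta+z)u=0$ to $-\partial_\nu u$, where $\Delta\ge0$. This is a classical pseudodifferential operator with parameter $\sqrt z$. After $d+2$ derivatives in $z$, the traces below exist. They have asymptotic expansions with local coefficients that depend smoothly on the hypersurface [6]. We write $[\,\cdot\,]_r$ for the coefficient of $z^{(d+2-r)/2}$, read off in this way.

Hadamard's formula [7] gives $\dot\lambda_j=\int\rho\,(\partial_\nu u_j)^2$, summed over eigenspaces when necessary. Since $I_r=[-\log\det(\Delta+z)]_r$, it follows that
$$dI_r[\rho]=[\operatorname{Tr}\rho\Lambda]_r. \tag{A.1}$$
The bilinear form of $\Lambda$ is $\int_\Omega\nabla u\cdot\nabla v+zuv$. Differentiate it under a normal displacement $\rho$, keeping the boundary values fixed, so that $\dot u=-\rho\,\partial_\nu u$ on the boundary. The derivative is the form of $\Lambda\rho\Lambda-z\rho-\nabla^*\rho\nabla$. Hence
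$$d^2I_r[\rho,\rho]=[\operatorname{Tr}\rho\Lambda\rho\Lambda]_r+dI_r[H\rho^2]. \tag{A.2}$$

On a hyperplane, $\Lambda$ has symbol $e(\eta)=(|\eta|^2+z)^{1/2}$. (In this appendix, $\eta$ is a frequency variable.) There $dI_r=0$, and traces containing a single factor $e$ do not contribute for $r\ge d+4$. Differentiating (A.2) once more at the hyperplane gives
$$d^3I_r[\rho,\rho,\rho]=2\,\big[\operatorname{Tr}(\rho\,e(D))^3\big]_r. \tag{A.3}$$

We evaluate these traces by Feynman's formula
$$\int\prod_i e(\eta+\zeta_i)^{-2\alpha_i}\frac{d\eta}{(2\pi)^d}=\frac{\Gamma(\alpha-\frac d2)}{(4\pi)^{d/2}}\int\prod_i\frac{\sigma_i^{\alpha_i-1}}{\Gamma(\alpha_i)}\Big(z+\sum_{i<l}\sigma_i\sigma_l|\zeta_i-\zeta_l|^2\Big)^{\frac d2-\alpha}d\sigma. \tag{A.4}$$
Here $\alpha=\sum\alpha_i$, the variable $\sigma$ ranges over the simplex, and both sides are continued analytically in the $\alpha_i$.

### A.2 Proof of Lemma 2.1

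Pull the form $\int|\nabla v|^2+zv^2$ back to the half-space by $(x,y)\mapsto(x,y)+u(x)$. The result is the flat form plus a form $V$. The coefficients of $V$ are power series in $\nabla u$ with no constant term, and they do not depend on $y$.

Let $\mathsf E$ and $\mathsf R$ be the flat Poisson operator and Dirichlet resolvent. The form of $\Lambda$ with respect to $dx$ is
$$e(D)+\sum_{l\ge1}(-1)^{l-1}\mathsf E^TV(\mathsf RV)^{l-1}\mathsf E .$$
By (A.1), the variation of $I_r$ in a direction $\phi$ is the trace of this operator against $\phi$ times another power series in $\nabla u$. Put the frequency $\xi_{i_0}$ in the slot $\phi$. Every other slot carries a gradient, which accounts for the factor $\prod_{i\ne i_0}|\xi_i|$. The coefficients in degree $m$ have total size at most $C^m$.

Each term is an integral over $\eta$ of a product of half-line operators at frequencies $\eta+\zeta_i$. The $\zeta_i$ are vertices of a closed polygon of length $2\lambda$. Such a polygon lies in a ball of radius $\lambda/2$, so after translating $\eta$ we have $|\zeta_i|\le\lambda/2$.

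Take $d+2$ derivatives in $z$ and rescale $\eta$. The term becomes $z^{(d+1)/2-d-2}F(z^{-1/2})$, where $F(\sigma)$ is the same differentiated integral at $z=1$, with frequencies $\eta+\sigma\zeta_i$.

Now let $\sigma$ be complex with $|\sigma|\lambda/2\le1-1/r$, and let $|z-1|\le c\langle\eta\rangle^2/r$. Then
$$\operatorname{Re}\big((\eta+\sigma\zeta_i)^2+z\big)\ge c\langle\eta\rangle^2/r .$$
Use the norm $(\|\partial_yv\|^2+\langle\eta\rangle^2\|v\|^2)^{1/2}$ on the half-line. By coercivity, $\mathsf R$ has norm at most $Cr$ from the dual space. The square of the norm of $\mathsf E$ is at most $Cr\langle\eta\rangle$. The form $V$ is bounded by a constant times its coefficients.

So the undifferentiated integrand is at most $(Cr)^m\langle\eta\rangle$. Cauchy's estimate in $z$ makes its derivative of order $d+2$ integrable in $\eta$. Thus $F$ is holomorphic on the above disc, with $|F|\le(Cr)^{m+d+2}$.

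The required coefficient is that of $\sigma^{r-1}$. By Cauchy's estimate in $\sigma$, it is at most $r^{Cm}(\lambda/2)^{r-1}$. Finally, $|c_{\lfloor r/2\rfloor}|\ge r^{-C}2^{-r}$. ∎

### A.3 Proof of Lemma 2.2

By (A.4), the coefficient of $|\xi|^{2j}$ in $(2\pi)^{-d}\,e*e$ is $c_jz^{d/2+1-j}$. With (A.2), this gives the quadratic term.

Next apply (A.4) to (A.3). Put $i=j+1$, and let $(x)_l$ be the rising factorial. The symbol of $d^3I_{2j+1}$ is
$$\frac{2(-1)^i\,\Gamma(i-\frac{d+3}2)}{(4\pi)^{d/2}\,\Gamma(2i-\frac32)}\sum_{l_1+l_2+l_3=i}\ \prod_{a=1}^3\frac{(-\frac12)_{i-l_a}}{l_a!}\,|\xi_a|^{2l_a}.$$
Define $\Phi_i$ as the sum, multiplied by $-\pi/(-\frac12)_i$. Stirling's formula gives the bounds on $\kappa_j$.

The part with $l_1=0$ is $-\pi$ times the coefficient of $\sigma^i$ in $\sqrt{(1-x\sigma)(1-y\sigma)}$. Moving the Cauchy contour onto the cut gives (2.1). The absolute coefficients of this part have a bounded sum, because those of $\sqrt{1-\sigma}$ are summable.

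For $l_1=l\ge1$, all terms have the same sign. By Vandermonde's identity, their absolute sum is
$$\frac\pi{l!}\,\frac{|(-\frac12)_{i-l}|}{|(-\frac12)_i|}\,\big((-\tfrac12)_l\big)^2\binom{i+l-2}{2l-2}\ \le\ \frac{(C/i)^l\,(2i)^{2l-2}}{l!}.$$
This proves the last assertion. ∎

As a check, for $d=1$ these formulas give the known terms $\frac1{256\sqrt\pi}\int\kappa^2$ and $\frac1{315\pi}\int\kappa^3$ of the planar heat trace [16].

### A.4 Proof of Lemma 2.3

On the parallel hypersurfaces at distance $y$, the operator $\Lambda$ satisfies the Riccati equation
$$\Lambda^2-\partial_y\Lambda+H\Lambda=\Delta_y+z,$$
as in [13]. Put $\mathsf b=\mathrm{II}(\eta,\eta)$, so that $\partial_ye=\mathsf b/e$. Solving at the centre of normal coordinates gives the symbol
$$e+\Big(\frac{\mathsf b}{2e^2}-\frac H2\Big)+\Big(-\frac{5\mathsf b^2}{8e^5}+\frac{\mathsf c(\eta,\eta)}{e^3}+\frac{\mathsf c_0}e+\text{terms odd in }\eta\Big)+\cdots. \tag{A.5}$$
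The coefficient $-5/8$ comes from $\partial_y(\mathsf b/2e^2)-(\mathsf b/2e^2)^2$, divided by $2e$. The coefficients $\mathsf c$ and $\mathsf c_0$ are quadratic in $\mathrm{II}$, and they include the Ricci and scalar curvature terms of $\sqrt{\Delta_S+z}$. The odd terms are linear in $\nabla\mathrm{II}$ and affect neither principal symbol in the lemma.

By (A.2), the Hessian is, up to a multiplication operator, the operator whose kernel is the square of the kernel of $\Lambda$. So its symbol is the convolution square of (A.5). The volume density in normal coordinates only changes $\mathsf c$ and $\mathsf c_0$.

Consider the convolution of two terms with denominators $e^{2\alpha_1}$ and $e^{2\alpha_2}$. Use (A.4), shifting $\eta$ in the numerators as well. The relevant coefficient, divided by $c_j$, is a finite sum of ratios of Gamma functions. By Stirling's formula, it has an expansion in the powers $j^{\alpha_1+\alpha_2+1-l}$, $l\ge0$, valid in a right half-plane.

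Each contraction of two integration variables lowers the power by one. The leading coefficient is therefore found by setting $\eta=\xi/2$ in the numerators and multiplying by $1/(\Gamma(\alpha_1)\Gamma(\alpha_2))$. The remaining factor is nonzero and depends only on $\alpha_1+\alpha_2$ and on the total degree of the numerators.

In weight one, only $e*(\mathsf b/e^2)$ contributes. It gives a nonzero multiple of $k$ of order $j^{3/2}$, and a multiple of $H$ of order $j^{1/2}$. The arguments of their Gamma functions differ by integers, so the ratio of the two is rational in $j$. This proves (a).

In weight two, all the powers of $j$ are integers. The power $j^3$ occurs only in $2e*(-5\mathsf b^2/8e^5)$ and in $(\mathsf b/2e^2)*(\mathsf b/2e^2)$. Its coefficient is a nonzero multiple of
$$\Big(-\frac5{4\,\Gamma(-\frac12)\Gamma(\frac52)}+\frac14\Big)k^2=\Big(\frac5{6\pi}+\frac14\Big)k^2 .$$
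Subtracting $P^{2j}$ changes the symbol by Ricci and scalar curvature terms of degree at most two in $j$.

After removing the polynomial part and a multiple of $1/j$, each coefficient is holomorphic and $O(|j|^{-2})$ in a right half-plane. Mellin inversion writes it as $\int_0^1y^{j-j_0}G(y)\,dy$ with $G$ bounded. The function $1/j$ has this form too. This proves (b). ∎

## Appendix B. Localization on a curved base

We use dilated units. Choose $r_1$ with $N^{r_1}\ge M^{d+110}$. Take $K_0$ so large that small functions satisfy $\|(1+P)^{r_1+q_0}\rho\|\le M^{-60}$.

### B.1 Charts

Put $D_0=N^3$ and $\varrho=D_0^{d+5}$. Call a function $g$ *slow of size $\sigma$* if it is supported in a ball of radius $O(\varrho)$ and
$$|\partial^\alpha g|\le C\sigma(CD_0/\varrho)^{|\alpha|}\qquad\text{for }|\alpha|\le4D_0 .$$
Integration by parts gives, for each fixed $l$,
$$\int(\varrho|\xi|/D_0)^l\,(1+D_0|\xi|)^{2D_0}\,|\hat g|\,d\xi\le C_l\,\sigma D_0^d. \tag{B.1}$$
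Let $\mathcal H^i$ have the norm $\|(D_0^{-2}+|D|^2)^{i/2}u\|$. By (B.1), multiplication by $g$ has norm $O(\sigma D_0^d)$ on $\mathcal H^i$ for $|i|\le2D_0$.

The cutoffs of [11, §1.4], applied to a grid of side $\varrho$ in $\mathbb R^n$, give a partition of unity $(\chi_\alpha)$ on $S$ with bounded overlap. Its members are slow of size $1$ in graph charts, because $S$ is analytic at a scale much larger than $\varrho$.

After a larger cutoff, the graph function $h$ of a chart is slow of size $\tau\varrho^2\lesssim\tau$. The metric is $1+\nabla h\otimes\nabla h$. So $\tilde\Delta=D_0^{-2}+\Delta_S$ differs from its flat version by an operator of norm $\lesssim\tau^2$ from $\mathcal H^i$ to $\mathcal H^{i-2}$. By telescoping, for functions supported in the chart and $j\le D_0$,
$$\big\|\Delta_S^j-|D|^{2j}\big\|_{\mathcal H^i\to\mathcal H^{i-2j}}\lesssim\tau^2,\qquad\|\tilde\Delta^ju\|\asymp\|u\|_{\mathcal H^{2j}}, \tag{B.2}$$
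as long as the indices lie in $[-2D_0,2D_0]$.

The commutator $[\tilde\Delta,\chi_\alpha]$ has norm $O(D_0^{d+3}/\varrho)=O(D_0^{-2})$ from $\mathcal H^i$ to $\mathcal H^{i-2}$. Hence $X_j(u)^2=\sum_\alpha\|\tilde\Delta^j\chi_\alpha u\|^2$ satisfies
$$X_j(u)\le X_{j-1}(\tilde\Delta u)+O(D_0^{-2})X_j(u).$$
Iterating gives $X_j(u)\le C\|\tilde\Delta^ju\|$.

Each fixed power $W$ of $W_q$ is comparable to a polynomial in $D_0^{-2}+\lambda^2$ with nonnegative coefficients and degree $O(N^2)$. Summing over its monomials proves (2.2). It also shows that $\|W(P)u\|$ and $\|W(|D|)u\|$ agree up to a factor $N^C$ in each chart.

### B.2 Proof of Proposition 2.4

Order the frequencies so that $|\xi_1|\ge|\xi_2|\ge\cdots$. Then $|\xi_i|\le\lambda\le m|\xi_2|$ and $\sum|\xi_i|=2\lambda$. Concavity of the logarithm gives $(1+c\lambda)^2\le\prod_i(1+c|\xi_i|)$ for $c\ge0$. So Lemma 2.1 bounds the $m$-linear symbol of $A_p$ by
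$$N^{Cm}m^{2q}\,W_q(|\xi_1|)\,W_q(|\xi_2|)\prod_{i\ge3}(1+|\xi_i|)\Big(1+\frac{\vartheta|\xi_i|}{N^2}\Big)^{N^2}. \tag{B.3}$$

Expand $A_p(S_\rho)$ in its Taylor series in $\rho$. Each term is a local multilinear form. Insert $\chi_\alpha$ in one argument, and replace every other argument by its product with the sum of the neighbouring cutoffs. In the chart we then have $u=(0,h)+\rho\nu$, where $\nu$ is a power series in $\nabla h$.

Consider a term of degree $m\ge2$ in $\rho$ and degree $l$ in $h$. Apply Young's inequality to (B.3). Put two factors $\rho$ in weighted $L^2$, including those that carry $\xi_1$ or $\xi_2$. Put all other Fourier transforms in weighted $L^1$, using (B.1) for $h$ and Cauchy–Schwarz for $\rho$. After summing over $\alpha$ by (2.2), the term is
$$\lesssim(N^C\tau)^l\,(N^C[\rho])^{m-2}\,\|\rho\|_q^2. \tag{B.4}$$

For the first variation in a direction $\phi$, take $i_0$ to be the slot of $\phi$. Then $\lambda$ is at most the sum of the frequencies of the factors $h$. Only degrees $r\ge r_1$ occur, so (B.1) gives
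$$|dA_p(S)[\phi]|\lesssim N^{-r_1}\|\phi\|_{L^1}.$$
This bounds the linear term by $M^{-100}$. It also bounds the constant term, since homogeneity gives $(d+2-r)A_r(S)=dA_r(S)[x\cdot\nu]$. Summing (B.4) over $m\ge3$ proves (a).

Reflection shows that the term $(m,l)$ of $A_r$ vanishes unless $m+l\equiv r\pmod2$. For even $p$, the term $(2,0)$ is the flat form of $p(|D|)$ by Lemma 2.2. By (B.2), we may replace it by the form of $p(P)$. Degrees below $r_1$ are negligible because $\rho$ is small. All other terms have $m+l\ge4$, so (B.4) proves (b).

For odd $p$, let $T$ be the sum over $\alpha$ of the terms $(3,0)$. Then (B.3) and (B.4) prove (c).

For (d), expand $\Phi_{N+1}$ into monomials. In each one, replace the powers of $|D|^2$ by powers of $\Delta_S$ using (B.2), and replace $dx$ by the area measure. Bound one factor in $L^\infty$ by the Sobolev inequality, at a cost $N^C$. Summing over $\alpha$ removes the cutoff. ∎

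## Appendix C. Proof of Lemma 2.5

We use Egorov's theorem [23] and the short-time parametrix of $U(s)=e^{-is(P-R)}$ [10], each to an order that depends only on $d$. For $K_0$ large, the estimates are uniform over bases.

Let $f$ be the distribution that represents $\ell_{\omega,g}$. Put $f_1=\psi_1(P/M)f$, where $\psi_1\in C_c^\infty(0,\infty)$ equals $1$ near $R/M$. Since $\|g\|_{L^1}^2\le2N/M$, we have $\|f_1\|^2\lesssim M^{d-1}$.

For symbols $c,c'$ of order zero, consider $\langle U(s)\mathrm{Op}(c)f_1,\mathrm{Op}(c')f_1\rangle$ for $|s|$ below half the injectivity radius.

- If $|s|\ge M^{-0.9}$, it is $O(M^{-10})$ by nonstationary phase, because the support of $f$ has diameter $O(N/M)$.
- If $|s|\le M^{-0.9}$, freezing the phase and amplitude in normal coordinates changes it by $O(M^{d-1.8})$.

Integrated in $s$, both errors are $o(M^{d-2})$. The frozen expression integrates to
$$(2\pi)^{1-d}R^{d-1}\int_{S^{d-1}}cc'\,|\hat f(Ru)|^2\,du .$$
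The function $\hat f(Ru)$ is the average of $\hat g(Ru\cdot\omega)$ and $\overline{\hat g(-Ru\cdot\omega)}$. So the integral concentrates on the ring of angle $\theta$ and on its antipode. For even $cc'$, Plancherel's theorem evaluates it as
$$C_\theta M^{d-2}\big(\|g\|^2\langle cc'\rangle_{\omega,\theta}+o(1)\big).$$

Let $c(s;\cdot)$ be real, Lipschitz in $s$, supported like $\tilde\gamma$, and such that $c(-s;-u)=c(s;u)$. Define
$$\mathcal Tc=Z^{-1/2}\int U(s/w)\,\mathrm{Op}(c(s))f_1\,ds .$$
The preceding computation gives
$$\langle\mathcal Tc,f_1\rangle=\sqrt Z\big(\|g\|^2\langle c(0)\rangle_{\omega,\theta}+o(1)\big),\qquad\langle\mathcal Tc,\mathcal Tc'\rangle=\|g\|^2\Big\langle\int cc'\,ds\Big\rangle_{\omega,\theta}+o(1). \tag{C.1}$$
The remainder in Egorov's theorem contributes $O(M^{-1}\|f_1\|)=o(\sqrt Z)$. Hence
$$\mathrm{Op}(F)\,\mathcal Tc=\mathcal T\big((F\circ\varphi_{s/w})\,c\big)+o_{L^2}(1). \tag{C.2}$$

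Put $u_0=\mathcal T\tilde\gamma$. Two integrations by parts in $s$, together with (C.2), give
$$\big(w^{-2}(P-R)^2+\mathrm{Op}(v(k))\big)u_0=Z^{-1/2}f_1+\mathcal T\mathsf r+o_{L^2}(1), \tag{C.3}$$
where $\mathsf r$ collects the derivatives of the cutoff. On each half-line, $\gamma$ is convex and bounded by $\frac12e^{-|s|}$. So $\|\mathsf r\|\le e_w:=Ce^{-cw}$, whatever $v$ is.

By (C.1)–(C.3), $\mathcal E_{\bar v}(u_0)=\|g\|^2E_{v,\bar v}+o(1)$, and $E_{v,v}=\Gamma_v+O(e_w)$. Pair (C.3) with $u$. Then apply Cauchy–Schwarz for $\mathcal E_v$, together with Gårding's inequality $\mathcal E_v(u)\ge(1-o(1))\|u\|^2$. This proves (a), after enlarging $e_w$.

For (b), use a quantization compatible with complex conjugation, so that $u_0$ is real. Let $u$ be the projection of $u_0$ onto $|\lambda-R|\le M^{1/4}$. Since $\|(P-R)u_0\|=O(1)$, we have $\|u-u_0\|=o(1)$. The unit-interval bound used for (3.5) gives
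$$|\langle u-u_0,f_1\rangle|\le C\|g\|_{L^1}M^{(d-1)/2-1/8}=o(\sqrt Z).$$
Pairing (C.3) with $u-u_0$ then shows that $\|(P-R)(u-u_0)\|=o(1)$. So $u$ has the stated properties. ∎

## Appendix D. Proof of Lemma 3.3

We use dilated units, and call an error *negligible* if it is $\widetilde O(\eta^5)\beta\|a\|\|b\|$.

*Patches.* Take a partition $\sum_\alpha\psi_\alpha^2=1$ on $S'$ at scale $\eta^{-9}$, with a graph chart centred on each patch. Let $t_\alpha$ be $t'$ times a cutoff at the same scale, with values in $[0,1]$ and equal to $1$ on the support of $\psi_\alpha$. Then
$$\int t'a'b'=\sum_\alpha\int t_\alpha\,(\psi_\alpha a')(\psi_\alpha b').$$
Replacing the metric by the flat one has relative cost $\lesssim\tau^2$. The commutators of $P^2/N$ with the $\psi_\alpha$ have size $O(\eta^9)$ on $a'$ and $b'$.

Let $a_\alpha$ and $b_\alpha$ be the Fourier truncations of $\psi_\alpha a'$ and $\psi_\alpha b'$ to $\big||\xi|-N\big|\le\eta$ and $\big||\xi|-N-\mu\big|\le\eta$. By (2.5) and Chebyshev's inequality, truncation causes a negligible error. The square sums of $\|a_\alpha\|$, $\|(|D|-N)a_\alpha\|$ and $\|b_\alpha\|$ obey the upper bounds of Proposition 3.2.

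*Sectors.* Take an angular partition $\sum_\iota\phi_\iota(\xi)^2=1$ at scale $N^{-3/4}$. At the frequencies in question,
$$\Big|1-\sum_\iota\phi_\iota(\xi)\phi_\iota(\xi')\Big|=O\big(N^{-1/4}|\xi-\xi'|\big).$$
By (3.5) and elliptic estimates, $\int(1+|\xi|)|\hat t_\alpha|=\widetilde O(\eta^{-9d}\beta)$. Since $N^{-1/4}\eta^{-9d}\le\eta^5$, we may replace $\int t_\alpha a_\alpha b_\alpha$ by
$$\sum_\iota\int t_\alpha\,a_{\alpha\iota}\,\overline{b_{\alpha\iota}},\qquad a_{\alpha\iota}=\phi_\iota(D)a_\alpha,\quad b_{\alpha\iota}=\phi_\iota(D)b_\alpha .$$

*Lines.* In a sector with axis $u$, we have $\xi\cdot u=|\xi|+O(N^{-1/2})$. Fix a line parallel to $u$, with parameter $s$. On it, $G=\overline{a_{\alpha\iota}}\,b_{\alpha\iota}$ has spectrum within $3\eta$ of $\mu$. The inequality $\|F\|_\infty^2\le\|F\|\|F'\|$ gives
$$\|G\|\le\|a_{\alpha\iota}\|^{1/2}\,\|(D_s-N)a_{\alpha\iota}\|^{1/2}\,\|b_{\alpha\iota}\|,$$
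with all norms taken on the line.

Multiply $G/\|G\|$ by the cutoff in $t_\alpha$ and by a constant phase. In the original units, the result is a source. The line differs from a geodesic by $O((N/M)^3)$, which causes a negligible error.

Choose a source $(\omega',g')$ of this form that nearly maximizes $\ell_{\omega',g'}(t')$. Each line integral is then at most $(1+o(1))\tau^{-3/2}\ell_{\omega',g'}(t')\|G\|$, up to that error. Hölder's inequality over lines, sectors and patches proves the first assertion.

*The original probe.* Replacing $a$ and $b$ by the corresponding multiples of $a^\circ$ and $b^\circ$ causes a negligible error. In the product $a^\circ b^\circ$:

- the part of frequency $2N+\mu$ is negligible, by integration by parts;
- the factor $a_*(\eta^8x_1)$ equals $1$ on the support of $b^\circ$;
- the tag varies by $\widetilde O(N^{-1/4}\beta)$ across the support of $\psi$.

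Up to errors that are negligible after normalization, it follows that
$$\int t\,a^\circ b^\circ=\frac12\,\|\psi(N^{1/4}\cdot)\|^2\int t(x_1,0)\cos(\mu x_1)\,g_*(\eta^6x_1)\,dx_1 .$$
The last integral equals $\tau^{-3/2}\ell_{\omega,g}(t)\,\|g_*(\eta^6\cdot)\|$, up to the same kind of error. Finally,
$$\|a^\circ\|^2\sim\tfrac12\eta^{-8}\|a_*\|^2\|\psi(N^{1/4}\cdot)\|^2,\qquad\|b^\circ\|^2\sim\tfrac12\|g_*(\eta^6\cdot)\|^2\|\psi(N^{1/4}\cdot)\|^2 .$$
Dividing by these norms gives the second assertion. ∎
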